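\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem*{mainlemma}{Main Lemma}

\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}

\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\spins}{\{\pm1\}}
\newcommand{\Cross}{\Gamma_{\beta,\beta'}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sign}{sign}

\begin{document}

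\title{Temperature chaos in short-range spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gibbs measures of a spin glass at two different temperatures are
predicted to be uncorrelated at large distances, however close the
temperatures are.
We prove this for three short-range Ising spin glasses with independent
couplings, with an exponential rate and for every pair of distinct
temperatures, zero included.

The first is the Edwards--Anderson model on~$\Z^d$, in any dimension,
after an arbitrarily small random perturbation of finite range that does
not depend on the temperatures.
The second is the bond-diluted Edwards--Anderson model on~$\Z^d$, with no
perturbation, for an interval of densities that extends beyond the
percolation threshold.
The third is the Gaussian spin glass on the three-dimensional
Migdal--Kadanoff lattice.
For this last model we also verify spin-glass order at low temperatures,
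so the orders selected at two such temperatures are asymptotically
independent.
\end{abstract}

\maketitle

\section{Introduction}
Any change of temperature is expected to rearrange completely the
large-scale pattern of spins in a spin glass.
This prediction, known as temperature chaos, was made by Fisher and
Huse~\cite{FisHus86} and by Bray and Moore~\cite{BraMoo87}, after work of
McKay, Berker and Kirkpatrick on hierarchical
models~\cite{McKBerKir82}.
See~\cite{NewSte03} for background on short-range spin glasses.

Spin glasses motivated the search for deterministic interactions whose
Gibbs measures diverge as the temperature goes to zero.
Such interactions were found by van~Enter and Ruszel~\cite{vEnRus07} and by
Chazottes and Hochman~\cite{ChaHoc10}.
Coronel and Rivera-Letelier~\cite{CorRiv15} showed that a small
perturbation of a suitable interaction produces divergence along any given
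sequence of temperatures, and there are now finite-range examples in the
plane~\cite{ChaShi20,BarBisDalThi22,GaySabTaa23}.
All of these interactions are built for the purpose, and divergence at zero
temperature is a different property from the one predicted for spin glasses.

The prediction itself has been confirmed in mean-field models: by Panchenko
for generic mixed even $p$-spin models~\cite{Pan16}, and recently by Aronow
and Lopatto for the Sherrington--Kirkpatrick model in zero
field~\cite{AroLop26}.
See~\cite{GanGinHim26} for directed polymers.
In finite dimensions, Chatterjee proved that the Edwards--Anderson model is
chaotic under a partial resampling of its couplings~\cite{Cha23}, see also
Chen, Kim and Sen~\cite{CheKimSen24}.
A change of temperature brings in no fresh randomness, so these results on
disorder chaos do not apply to it.
In this paper we prove temperature chaos for several short-range spin
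glasses.
We know of no earlier proof for a model of this kind.

We use the following terminology.
Let~$V$ be a finite set, and for~$\sigma$ in~$\spins^V$ and~$A \subset V$
put~$\sigma_A := \prod_{x \in A} \sigma_x$.
A \emph{potential} is a function~$U \colon \spins^V \to \R$.
For~$\beta$ in~$(0, +\infty)$ its \emph{Gibbs measure}~$\rho_\beta$ is the
probability measure proportional to~$\exp(\beta U)$, and~$\rho_\infty$ is the
uniform measure on the maximizers of~$U$, which are called \emph{ground
states}.
We write~$\langle \cdot \rangle_\beta$ for the integral with respect
to~$\rho_\beta$.
When~$U$ is random, the \emph{cross-correlation} of two inverse
temperatures is
$$ \Cross(x, y)
:=
\E \left[ \langle \sigma_x \sigma_y \rangle_\beta \,
\langle \sigma_x \sigma_y \rangle_{\beta'} \right]. $$
Given~$U$, let~$\sigma$ and~$\sigma'$ be independent samples
of~$\rho_\beta$ and~$\rho_{\beta'}$.
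Their \emph{overlap} $R_{\beta, \beta'} := |V|^{-1} \sum_{x} \sigma_x
\sigma'_x$ satisfies
\begin{equation}
\label{e:overlap}
\E \left[ R_{\beta, \beta'}^2 \right]
=
|V|^{-2} \sum_{x, y \in V} \Cross(x, y).
\end{equation}
There is \emph{spin-glass order} at~$\beta$ if~$\Gamma_{\beta, \beta}$ does
not decay with distance.
There is \emph{temperature chaos} if~$\Cross$ decays whenever~$\beta \neq
\beta'$.
A ferromagnet at low temperatures has the first property and not the
second.

We prove temperature chaos for arbitrarily small perturbations of the
Edwards--Anderson model (\S\ref{ss:EA}), for the diluted Edwards--Anderson
model (\S\ref{ss:diluted}), and on the hierarchical lattice
(\S\ref{ss:hierarchical}).
All three results are deduced from one inequality, stated
in~\S\ref{ss:cells}.

Two things are not proved here.
Our method does not reach the Edwards--Anderson model on~$\Z^d$ that is
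neither perturbed nor diluted.
Nor do we prove that the models on~$\Z^d$ have spin-glass order at positive
temperature; this is expected for~$d \ge 3$, and is a well-known open problem.
On~$\Z^d$ our theorems say that whatever order is present at one
temperature, including the order of the ground state, is absent at every
other.
On the hierarchical lattice we prove both order and chaos.

\subsection{The Edwards--Anderson model}
\label{ss:EA}
Fix~$d \ge 2$.
Let~$(J_e)$ be independent random variables indexed by the nearest-neighbor
edges of~$\Z^d$, with a common symmetric law that has a density.
The usual choice is the Gaussian law.
The Edwards--Anderson model~\cite{EdwAnd75} on a finite subset~$\Lambda$
of~$\Z^d$ is given by the potential~$\sum_{e \subset \Lambda} J_e \sigma_e$.

Call a site \emph{even} or \emph{odd} according to the parity of the sum of
its coordinates.
For~$v$ in~$\Lambda$, let~$\cA(v)$ be the family of nonempty sets of
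neighbors of~$v$ in~$\Lambda$ that have an even number of elements.
Let~$(\xi_{v, A})$ be standard Gaussian variables, independent of each other
and of~$(J_e)$, and for~$\varepsilon > 0$ put
\begin{equation}
\label{e:perturbed}
U(\sigma)
:=
\sum_{e \subset \Lambda} J_e \sigma_e
+
\varepsilon \sum_{\substack{v \in \Lambda \\ v \text{ even}}} \,
\sum_{A \in \cA(v)} \xi_{v, A} \, \sigma_A.
\end{equation}
The perturbation has range~$2$, adds no spins, and keeps the spin-flip
symmetry.

\begin{theoalph}[Temperature chaos near the Edwards--Anderson model]
\label{t:EA}
For every~$d \ge 2$, every~$\varepsilon > 0$, and all~$0 < \beta < \beta' \le
+\infty$, there are~$C, c > 0$ such that for every finite subset~$\Lambda$
of~$\Z^d$ and all~$x, y$ in~$\Lambda$, the potential~\eqref{e:perturbed}
satisfies
$$ |\Cross(x, y)| \le C \exp(- c \| x - y \|_1)
\quad \text{and} \quad
\E \left[ R_{\beta, \beta'}^2 \right] \le \frac{C}{|\Lambda|}. $$
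\end{theoalph}

So the overlap is at most of order~$|\Lambda|^{-1/2}$, as it is for two
independent sequences of coin tosses.
As in~\cite{CorRiv15}, chaos is obtained after an arbitrarily small
perturbation.
Here the interaction being perturbed is the standard one, and a single
perturbation works for all pairs of temperatures.
For given~$\beta$ and~$\beta'$, a diagonal argument shows that the overlap
still goes to zero if~$\varepsilon \to 0$ slowly enough
as~$|\Lambda| \to +\infty$.

The proof of Theorem~\ref{t:EA} is in~\S\ref{s:EA}.

\subsection{The diluted model}
\label{ss:diluted}
Let the~$J_e$ be independent standard Gaussian variables, and
let~$(\omega_e)$ be an independent bond percolation on~$\Z^d$ with
parameter~$p$.
The \emph{diluted Edwards--Anderson model} on~$\Lambda$ is given by
\begin{equation}
\label{e:diluted}
U(\sigma) := \sum_{e \subset \Lambda} \omega_e J_e \sigma_e.
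\end{equation}
Its couplings are nearest-neighbor, independent and identically distributed.
Denote by~$p_c$ the critical probability of bond percolation on~$\Z^d$.

\begin{theoalph}[Temperature chaos in the diluted model]
\label{t:diluted}
For every~$d \ge 2$ there is~$p_* > p_c$ with the following property.
For every~$p < p_*$ and all~$0 < \beta < \beta' \le +\infty$ there
are~$C, c > 0$ such that the potential~\eqref{e:diluted} satisfies
$$ |\Cross(x, y)| \le C \exp(- c r) $$
whenever~$\Lambda$ is finite, $y$ is in~$\Lambda$, and the cube~$x + \{-r,
\ldots, r\}^d$ is contained in~$\Lambda \setminus \{ y \}$.
In particular, $\E [ R_{\beta, \beta'}^2 ] \to 0$ as~$\Lambda$ runs through
cubes of growing size.
\end{theoalph}

The number~$p_*$ does not depend on the temperatures.
The case of interest is~$p_c < p < p_*$.
In this case there is long-range order at zero temperature,
because~$\Gamma_{\infty, \infty}(x, y)$ is the probability that~$x$ and~$y$
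are joined by an open path in~$\Lambda$.

The proof of Theorem~\ref{t:diluted} is in~\S\ref{s:diluted}.

\subsection{The hierarchical lattice}
\label{ss:hierarchical}
Let~$G_0$ be a single edge with endpoints~$a$ and~$b$.
Obtain~$G_{n + 1}$ from~$G_n$ by replacing each edge by four parallel paths
of length~$2$.
The graph~$G_n$ has~$8^n$ edges, and the distance from~$a$ to~$b$ is~$2^n$.
This is the lattice on which the Migdal--Kadanoff renormalization of the
three-dimensional model is exact.
Temperature chaos on such lattices was studied in the physics
literature, see~\cite{BanBra87,NifHil92}.
Consider on~$G_n$ the potential~$\sum_e J_e \sigma_e$ with independent
standard Gaussian couplings, and
put~$m_n(\beta) := \langle \sigma_a \sigma_b \rangle_\beta$.

\begin{theoalph}[Order and chaos on the hierarchical lattice]
\label{t:hierarchical}
For all~$0 < \beta < \beta' \le +\infty$ there is~$c > 0$ such that for
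every~$n \ge 1$ we have
$$ \left| \E [ m_n(\beta) m_n(\beta') ] \right| \le \exp(- c \, 2^n). $$
Moreover, there is a finite~$\beta_0$ such that for every~$\beta \ge \beta_0$
we have~$|m_n(\beta)| \to 1$ in probability.
Hence for~$\beta_0 \le \beta < \beta' \le +\infty$ the pair~$(m_n(\beta),
m_n(\beta'))$ converges in law to a pair of independent uniform signs.
\end{theoalph}

\begin{coro}
\label{c:sign changes}
In every nonempty open interval contained in~$[\beta_0, +\infty)$, the number
of sign changes of~$m_n$ goes to infinity in probability.
\end{coro}

Both statements are proved in~\S\ref{s:hierarchical}.

\subsection{Forgetful cells}
\label{ss:cells}
Summing over some of the spins produces effective couplings that depend
nonlinearly on the temperature.
That a change of temperature should then act like a random perturbation of
the couplings is an idea from the physics
literature~\cite{BraMoo87,BanBra87,NifHil92}.
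That gauge symmetry turns a random perturbation into decay of correlations is
the idea behind Chatterjee's theorem~\cite{Cha23}.
We join the two by means of a Markov chain that alternates between the
temperatures, and we use percolation where~\cite{Cha23} uses a Hermite
expansion.

A \emph{cell} consists of a finite set of sites~$W$, a subset~$\partial W$ of
\emph{terminals}, and a random potential~$U = \sum_A a_A \sigma_A$.
Here~$A$ runs through some family of nonempty subsets of~$W$ of even size,
and the~$a_A$ are independent symmetric random variables with densities.
The sites in~$W \setminus \partial W$ are \emph{inner}.
The \emph{effective potential} of the cell is the function of~$s$
in~$\spins^{\partial W}$ given by
$$ U_\beta(s)
:=
\frac{1}{\beta} \log \sum_{\sigma|_{\partial W} = s} \exp(\beta U(\sigma))
- \text{const},
\qquad
U_\infty(s) := \max_{\sigma|_{\partial W} = s} U(\sigma) - \text{const}, $$
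where the constant is chosen so that the sum over~$s$ is zero.
It is a random element of the vector space~$\cE$ spanned by the
functions~$s_A$, for nonempty subsets~$A$ of~$\partial W$ of even size.
Each~$\tau$ in~$\spins^{\partial W}$ acts on~$\cE$ by the \emph{gauge
transformation} $(\tau Y)(s) := Y(\tau s)$.
The law of~$U_\beta$ is gauge invariant, since the~$a_A$ are independent and
symmetric.

Fix~$0 < \beta < \beta' \le +\infty$, and put~$X := U_\beta$
and~$Y := U_{\beta'}$.
Let~$(Y_j)_{j \ge 0}$ be the stationary Markov chain in which~$Y_0$ has the
law of~$Y$, and a step is made by first sampling~$X$ given the current value
of~$Y$, and then sampling~$Y$ given this value of~$X$.
For~$j \ge 1$ and~$q$ in~$[0, 1]$, the cell is \emph{$(j, q)$-forgetful} if
the law of~$(Y_0, Y_j)$ can be written as
\begin{equation}
\label{e:forgetful}
(1 - q) Q' + q Q'',
\end{equation}
where~$Q'$ and~$Q''$ are probability measures on~$\cE \times \cE$ and~$Q'$ is
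invariant under gauge transformations of the second coordinate alone.
Every cell is $(j, 1)$-forgetful.
A cell is \emph{forgetful} if for each~$q$ in~$(0, 1)$ it is
$(j, q)$-forgetful for all large~$j$.

A \emph{system of cells} on a finite set~$V$ is a finite family of
independent cells with sites in~$V$, such that an inner site of a cell
belongs to no other cell.
Its potential is the sum of the potentials of its cells.
A site of~$V$ is \emph{outer} if it is not an inner site of any cell.

\begin{mainlemma}
Let~$j \ge 1$, and consider a system of cells in which each cell~$c$ is
$(j, q_c)$-forgetful.
Declare each cell~$c$ open with probability~$q_c$, independently, and join
two sites if they are terminals of the same open cell.
Then for all outer sites~$x$ and~$y$ we have
$$ |\Cross(x, y)|^{2j} \le \P( x \text{ is connected to } y ). $$
\end{mainlemma}

The proof is in~\S\ref{s:cells}.

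\section{Forgetful cells}
\label{s:cells}
We prove the Main Lemma in~\S\ref{ss:main}, and give two criteria for a cell
to be forgetful in~\S\ref{ss:criteria}.
In the rest of the paper~$0 < \beta < \beta' \le +\infty$ are fixed, unless
stated otherwise.

For a pair of random vectors~$(X, Y)$, denote by~$\pi$ the law of~$Y$ and
define an operator on~$L^2(\pi)$ by
$$ (P f)(Y) := \E \big[ \, \E [ f(Y) \mid X ] \mid Y \, \big]. $$
This is the transition operator of the chain~$(Y_j)$.
It is self-adjoint, and
\begin{equation}
\label{e:positive}
(f, P f)_{L^2(\pi)} = \left\| \E [ f(Y) \mid X ] \right\|_2^2,
\end{equation}
so its spectrum is contained in~$[0, 1]$.

\subsection{Proof of the Main Lemma}
\label{ss:main}
Let~$\bX = (X_c)_c$ and~$\bY = (Y_c)_c$ be the families of effective
potentials at~$\beta$ and~$\beta'$.

\partn{1}
We claim that the marginal of~$\rho_{\beta'}$ on the outer sites is almost
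surely the Gibbs measure at~$\beta'$ of the potential~$\sum_c Y_c$.
For finite~$\beta'$ this follows by summing over the inner spins, one cell at
a time.
Suppose~$\beta' = +\infty$.
The maximizers of~$\sum_c Y_c$ are the restrictions of the ground states.
The coefficients are independent and have densities, so almost surely two
configurations with the same potential give the same value to every
monomial~$\sigma_A$ of the system.
Thus the ground states form a coset of a subgroup of~$\spins^V$, and
restriction maps the uniform measure on this coset to the uniform measure on
its image.
This proves the claim.

It follows that~$\langle \sigma_x \sigma_y \rangle_{\beta'} = f(\bY)$ for a
measurable function~$f$ with~$|f| \le 1$, and that for every choice of
signs~$\tau$ on the outer sites
\begin{equation}
\label{e:covariance}
f(\tau \bY) = \tau_x \tau_y f(\bY).
\end{equation}
In the same way~$\langle \sigma_x \sigma_y \rangle_\beta$ is a function
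of~$\bX$, bounded by~$1$ in absolute value.

\partn{2}
Let~$P$ be the operator and~$(\bY_i)$ the chain associated with the
pair~$(\bX, \bY)$.
Conditioning on~$\bX$ and using~\eqref{e:positive}, we get
$$ |\Cross(x, y)|^2
\le
\left\| \E [ f(\bY) \mid \bX ] \right\|_2^2
=
(f, P f). $$
The spectral measure of~$f$ for~$P$ is carried by~$[0, 1]$ and has
mass~$\| f \|_2^2 \le 1$.
By H\"older's inequality $(f, P f)^j \le (f, P^j f)$, and therefore
\begin{equation}
\label{e:power}
|\Cross(x, y)|^{2j} \le \E \left[ f(\bY_0) f(\bY_j) \right].
\end{equation}

\partn{3}
The pairs~$(X_c, Y_c)$ are independent, so~$(\bY_i)$ is made of independent
copies of the chains of the individual cells.
We can thus sample~$(\bY_0, \bY_j)$ by first choosing which cells are open,
and then using, independently, the measure~$Q''$ of~\eqref{e:forgetful} in
each open cell and the measure~$Q'$ in each closed cell.

Condition on a set of open cells for which~$x$ is not connected to~$y$.
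Let~$\tau$ be equal to~$-1$ on the connected component of~$x$, and to~$+1$ on
the other outer sites.
On the terminals of an open cell~$\tau$ is constant, so it acts trivially on
the space~$\cE$ of that cell.
In a closed cell, applying~$\tau$ to the second coordinate preserves~$Q'$.
Hence~$(\bY_0, \tau \bY_j)$ and~$(\bY_0, \bY_j)$ have the same conditional
law.
Since~$\tau_x \tau_y = -1$, it follows from~\eqref{e:covariance} that the
conditional expectation of~$f(\bY_0) f(\bY_j)$ is zero.
For any other set of open cells it is at most~$1$.
Together with~\eqref{e:power}, this proves the Main Lemma.
\qed

\subsection{Two criteria}
\label{ss:criteria}

\begin{lemm}
\label{l:mixing}
A cell is forgetful if the following conditions hold:
\begin{enumerate}
\item[(a)]
for some~$k \ge 1$ the law of~$(Y_0, Y_k)$ is absolutely continuous with
respect to~$\pi \otimes \pi$;
\item[(b)]
every~$f$ in~$L^2(\pi)$ with~$P f = f$ is constant.
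\end{enumerate}
\end{lemm}

\begin{proof}
Put~$\Pi f := \int f \dd \pi$.
By~(b) and the spectral theorem, $P^i f \to \Pi f$ for every~$f$
in~$L^2(\pi)$.
Let~$w_k$ be the density of~$(Y_0, Y_k)$.
As~$P$ is self-adjoint, the density of~$(Y_0, Y_{k + i})$ is~$w_{k + i} = (I
\otimes P^i) w_k$.
The operators~$I \otimes P^i$ are contractions of~$L^1(\pi \otimes \pi)$.
They converge to~$I \otimes \Pi$ on finite sums of products of bounded
functions, and hence on all of~$L^1(\pi \otimes \pi)$.
Therefore~$w_j \to (I \otimes \Pi) w_k = 1$ in~$L^1(\pi \otimes \pi)$.

Put~$\widetilde{w}_j(y, y') := \min_\tau w_j(y, \tau y')$.
Since~$\pi$ is gauge invariant, the measure~$\widetilde{w}_j \cdot (\pi
\otimes \pi)$ is invariant under gauge transformations of the second
coordinate.
It is dominated by the law of~$(Y_0, Y_j)$, and its mass is at
least~$1 - 2^{|\partial W|} \| w_j - 1 \|_1$.
As soon as this mass exceeds~$1 - q$, its normalization can be taken as~$Q'$
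in~\eqref{e:forgetful}.
\end{proof}

\begin{lemm}
\label{l:additive}
Suppose that in linear coordinates~$\cE = \R^m$ we have
$$ X = \xi + g(J)
\quad \text{and} \quad
Y = \xi + g'(J), $$
where~$\xi$ is a nondegenerate Gaussian vector, $J$ is an independent random
vector in~$\R^n$ with a density, and~$g, g' \colon \R^n \to \R^m$ are
continuous.
Suppose there is an open subset of~$\R^n$ of full Lebesgue measure, on each of
whose connected components the map~$h := g' - g$ is real analytic and has an
image contained in no affine hyperplane.
Then the cell is forgetful.
\end{lemm}

\begin{proof}
\partn{1}
Let~$J_1, \ldots, J_m$ be independent copies of~$J$.
We show that $h(J_1) + \cdots + h(J_m)$ has a density.
Let~$O_1, \ldots, O_m$ be components of the open set, not necessarily
distinct.
For a proper linear subspace~$L$ of~$\R^m$, each~$O_i$ has a point at which
the image of~$Dh$ is not contained in~$L$, since otherwise~$h(O_i)$ would lie
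in a translate of~$L$.
Choosing points one after the other, we find~$z_i$ in~$O_i$ such that the
images of~$Dh(z_1), \ldots, Dh(z_m)$ span~$\R^m$.
So the analytic map~$(z_i)_i \mapsto \sum_i h(z_i)$ is a submersion at some
point of~$O_1 \times \cdots \times O_m$, and therefore at almost every point.
Such a map sends absolutely continuous measures to absolutely continuous
measures.

It follows that the law~$\nu$ of~$\sum_{i = 1}^m (h(J_i') - h(J_i))$, for~$2m$
independent copies of~$J$, is absolutely continuous.

\partn{2}
The density of~$\xi$ is positive everywhere.
Hence~$\pi$ is equivalent to Lebesgue measure, and the conditional law of~$J$
given any value of~$X$, or of~$Y$, is equivalent to the law of~$J$.
Since~$Y - X = h(J)$, a step of the chain subtracts one value of~$h$ and adds
another, with arguments drawn from these conditional laws.
Thus the conditional law of~$Y_m - Y_0$ given~$Y_0$ is equivalent to~$\nu$.
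This gives condition~(a) of Lemma~\ref{l:mixing}.

If~$P f = f$, then~$\E [ (f(Y_m) - f(Y_0))^2 ] = 0$.
So for $\nu$-almost every~$z$ we have~$f(\cdot + z) = f$ almost everywhere.
The vectors~$z$ with this property form a closed subgroup of~$\R^m$.
It has positive Lebesgue measure, so it is all of~$\R^m$, and~$f$ is constant.
This gives condition~(b).
\end{proof}

\section{The Edwards--Anderson model}
\label{s:EA}
In this section we prove Theorem~\ref{t:EA}.
The \emph{star with~$k$ terminals} is the cell with one inner site~$0$,
terminals~$1, \ldots, k$, and potential
$$ \sigma_0 \sum_{i = 1}^k J_i \sigma_i + \varepsilon \sum_A \xi_A \sigma_A. $$
Here~$A$ runs through all nonempty subsets of~$\{1, \ldots, k\}$ of even size,
and the variables~$J_i$ and~$\xi_A$ are as in~\S\ref{ss:EA}.

\begin{lemm}
\label{l:star}
For every~$\varepsilon > 0$ and every~$k \ge 0$, the star with~$k$ terminals
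is forgetful.
\end{lemm}

\begin{proof}
If~$k \le 1$, then~$\cE = \{ 0 \}$ and there is nothing to prove.
Suppose~$k \ge 2$.
In the basis~$(s_A)_A$ the coordinates of~$U_\beta$ are~$\varepsilon \xi_A +
g_{\beta, A}(J)$, where
\begin{align*}
g_{\beta, A}(J)
& :=
2^{-k} \sum_{s} s_A \, \frac{1}{\beta} \log \cosh \Big( \beta \sum_i J_i s_i
\Big),
\\
g_{\infty, A}(J)
& :=
2^{-k} \sum_{s} s_A \, \Big| \sum_i J_i s_i \Big|.
\end{align*}
We check the hypothesis of Lemma~\ref{l:additive}.

Let~$\kappa_\ell$ be the $\ell$-th derivative of~$\log \cosh$ at~$0$.
For even~$\ell \ge 2$ it is nonzero, because all the odd Taylor coefficients
of~$\tanh$ are nonzero.
In the expansion of a power of~$\sum_i J_i s_i$, the monomial~$J_A :=
\prod_{i \in A} J_i$ is always multiplied by~$s_A$.
Hence, for finite~$\beta$, the coefficient of~$J_A$ in the Taylor series
of~$g_{\beta, A'}$ at~$0$ is
\begin{equation}
\label{e:coefficient}
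\kappa_{|A|} \beta^{|A| - 1} \text{ if } A' = A,
\qquad
0 \text{ if } A' \neq A.
\end{equation}

Suppose~$\beta'$ is finite, so that~$h$ is analytic on~$\R^k$.
If~$\sum_A \lambda_A (g_{\beta', A} - g_{\beta, A})$ is constant,
then~\eqref{e:coefficient} gives~$\lambda_A ( (\beta')^{|A| - 1} -
\beta^{|A| - 1} ) = 0$ for every~$A$.
Since~$|A| \ge 2$, all the~$\lambda_A$ vanish.

Suppose~$\beta' = +\infty$, and take as open set the complement of the
hyperplanes~$\sum_i J_i s_i = 0$.
On each of its components the functions~$g_{\infty, A}$ are linear.
If~$\sum_A \lambda_A (g_{\infty, A} - g_{\beta, A})$ is constant on a
component, then the analytic function~$\sum_A \lambda_A g_{\beta, A}$ is
affine there, and hence on~$\R^k$.
Each~$J_A$ has degree at least~$2$, so by~\eqref{e:coefficient} all
the~$\lambda_A$ vanish again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:EA}]
Each edge has exactly one even endpoint, and the perturbation involves only
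odd sites.
So~\eqref{e:perturbed} is the potential of a system of stars, one centered at
each even site of~$\Lambda$, and each with at most~$2d$ terminals.
Put~$q := (8 d^2)^{-1}$.
By Lemma~\ref{l:star} there is~$j$, independent of~$\Lambda$, such that all
of these stars are $(j, q)$-forgetful.

Let~$x$ and~$y$ be distinct sites of~$\Lambda$.
If one of them is even, declare it to be a terminal of its own star, and
use~$q_c = 1$ for that cell.
Then~$x$ and~$y$ are outer, and at most two cells have been changed.

If~$x$ is connected to~$y$, then there is a sequence of~$\ell \ge \| x - y
\|_1 / 2$ distinct open cells, the first containing~$x$, and each sharing a
terminal with the next.
There are at most~$(4 d^2)^\ell$ sequences of distinct cells with these
incidences, and each is open with probability at most~$q^{\ell - 2}$.
By the Main Lemma,
$$ |\Cross(x, y)|^{2j}
\le
\sum_{\ell \ge \| x - y \|_1 / 2} (4 d^2)^\ell q^{\ell - 2}
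\le
2 q^{-2} \, 2^{- \| x - y \|_1 / 2}. $$
This is the first inequality of the theorem.
The second follows from it and from~\eqref{e:overlap}.
\end{proof}

\begin{rema}
The same proof applies to tori of even side.
It also gives more than is stated, because part~$2$ of~\S\ref{ss:main} bounds
the $L^2$~norm of~$\E [ \langle \sigma_x \sigma_y \rangle_{\beta'} \mid \bX ]$.
The marginal of~$\rho_\beta$ on the odd sites is a function of~$\bX$.
So even with full knowledge of this marginal, the best prediction
of~$\langle \sigma_x \sigma_y \rangle_{\beta'}$ has $L^2$~norm exponentially
small in~$\| x - y \|_1$.
\end{rema}

\section{The diluted model}
\label{s:diluted}
In this section we prove Theorem~\ref{t:diluted}.
We show in~\S\ref{ss:loops} that dilution creates forgetful cells, and
in~\S\ref{ss:erasing} that slightly above~$p_c$ there is no percolation once
half of them are erased.
The theorem is deduced in~\S\ref{ss:proof diluted}.
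Cubes are understood as subsets of~$\Z^d$.

\subsection{Loops}
\label{ss:loops}
Let~$e_1$ and~$e_2$ be the first two coordinate vectors.
For~$z$ in~$10 \Z^d$ let~$S_z$ be the unit square with vertices~$z$,
$z + e_1$, $z + e_1 + e_2$, and~$z + e_2$.
Call the first two vertices \emph{lower} and the last two \emph{upper}.
Given a percolation configuration~$\omega$, the square~$S_z$ is a \emph{loop}
if its four edges are open and no other edge at an upper vertex is open.
We view a loop as a cell whose terminals are the lower vertices, and whose
potential is the sum of~$J_e \sigma_e$ over its four edges.

\begin{lemm}
\label{l:loop}
A loop is forgetful.
\end{lemm}

\begin{proof}
Let~$J_0$ be the coupling between the terminals and~$J = (J_1, J_2, J_3)$ the
other three.
The space~$\cE$ has dimension~$1$, and the coordinate of~$U_\beta$ is~$J_0 +
g_\beta(J)$, where
$$ g_\beta(J) := \frac{1}{\beta} \artanh \prod_{i = 1}^3 \tanh (\beta J_i),
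\qquad
g_\infty(J) := \sign(J_1 J_2 J_3) \min_i |J_i|. $$
The Taylor series of~$g_\beta$ starts with~$\beta^2 J_1 J_2 J_3$.
So for finite~$\beta'$ the analytic function~$g_{\beta'} - g_\beta$ is not
constant.
The function~$g_\infty$ is linear on each component of the complement of
finitely many planes, and~$g_\beta$ is affine on no open set.
So~$g_\infty - g_\beta$ is not constant on any of these components.
In both cases Lemma~\ref{l:additive} applies with~$\xi = J_0$.
\end{proof}

\subsection{Erasing loops}
\label{ss:erasing}
Mark each point of~$10 \Z^d$ with probability~$s$, independently of each other
and of~$\omega$.
The \emph{reduced configuration} is obtained from~$\omega$ by closing the four
edges of every loop~$S_z$ for which~$z$ is marked.
Fix~$x$ in~$\Z^d$ and put~$B(n) := x + [-n, n]^d$.
Let~$H_n$ be the event that the reduced configuration has an open path
from~$B(5)$ to the complement of~$B(n)$.

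\begin{lemm}
\label{l:erasing}
There is~$p_* > p_c$, depending only on~$d$, such that for every~$p < p_*$
there are~$C, c > 0$ for which the following holds: If~$s = \frac{1}{2}$,
then~$\P(H_n) \le C \exp(- c n)$ for every~$x$ and every~$n \ge 100$.
\end{lemm}

The proof follows the method of Aizenman and Grimmett~\cite{AizGri91}.
We use the theorem of Menshikov and of Aizenman and Barsky: below~$p_c$, the
probability that a given site is joined to distance~$n$ decays exponentially
in~$n$, see~\cite[Theorem~5.4]{Gri99}.

\begin{proof}
For~$p < p_c$ the estimate follows from the theorem just quoted, so
suppose~$p_c \le p \le (1 + p_c)/2$.
Call an edge \emph{central} if its endpoints are in~$B(n - 30) \setminus
B(30)$.
For~$t$ in~$[p_c / 2, p]$, let~$\theta(t, s)$ be the probability of~$H_n$ when
central edges are open with probability~$t$ and the other edges with
probability~$p$.
An edge or a mark is \emph{pivotal} if changing its state changes
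whether~$H_n$ occurs.
The event~$H_n$ depends on finitely many variables and is decreasing in the
marks.
Hence
\begin{equation}
\label{e:Russo}
\partial_t \theta \le \sum_{e \text{ central}} \P(e \text{ is pivotal}),
\qquad
- \partial_s \theta = \sum_{z \in 10 \Z^d} \P(z \text{ is pivotal}).
\end{equation}

\partn{1}
Let~$e$ be a central edge.
Choose~$z = z(e)$ in~$10 \Z^d$ within sup-distance~$5$ of an endpoint of~$e$,
and put~$D := z + [-15, 15]^d$.
The cube~$D$ and its neighbors lie in~$B(n) \setminus B(5)$.
Call an edge \emph{internal}, \emph{crossing}, or \emph{external} if it has
two, one, or no endpoints in~$D$.
The edge~$e$ is internal.
Whether a square~$S_{z'}$ is a loop depends only on edges inside~$z' + [-2,
2]^d$, and these are either all internal or all external.
So the reduced state of the external edges does not depend on the other
edges, and reduction never changes a crossing edge.

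Suppose~$e$ is pivotal.
For one state of~$e$ the event~$H_n$ fails, so no path in the reduced
configuration realizes~$H_n$ without using an internal edge.
For the other state there is a self-avoiding path~$\gamma$ realizing~$H_n$.
It uses an internal edge, so its first and last vertices in~$D$, say~$u$
and~$u'$, are distinct.

Let~$D'$ be the graph obtained from~$D$ by removing the two upper vertices
of~$S_z$.
Its vertices are covered by unit squares of~$D'$, any two of which are linked
by a chain of such squares, consecutive ones sharing an edge.
So~$D'$ is $2$-connected.
By Menger's theorem it contains two vertex-disjoint paths from~$\{ u, u' \}$
to~$\{ z, z + e_1 \}$.

Now change~$\omega$ on the internal and crossing edges.
Open these two paths, the four edges of~$S_z$, the edge by which~$\gamma$
first enters~$D$, and the edge by which it last leaves~$D$.
Close all the other internal and crossing edges.
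In the new configuration~$S_z$ is a loop, and it is the only one in~$D$.
If~$z$ is not marked, then~$H_n$ occurs.
If~$z$ is marked, the remaining open edges that meet~$D$ form two dead ends,
so~$H_n$ does not occur.
Thus~$z$ is pivotal.

\partn{2}
The modification involves a bounded number of edges, whose parameters lie
in~$[p_c / 2, (1 + p_c) / 2]$.
So~$\P(e \text{ is pivotal})$ is at most a constant
times~$\P(z(e) \text{ is pivotal})$.
Each~$z$ is equal to~$z(e)$ for boundedly many~$e$.
By~\eqref{e:Russo} there is~$C_0 \ge 1 / p_c$, depending only on~$d$, such that
$$ \partial_t \theta \le - C_0 \, \partial_s \theta. $$
Put~$t_0 := p - 1 / (2 C_0)$, which is at least~$p_c / 2$.
The function~$s \mapsto \theta(t_0 + s / C_0, s)$ is nonincreasing
on~$[0, \frac{1}{2}]$, so~$\theta(p, \frac{1}{2}) \le \theta(t_0, 0)$.
The last number is at most the probability that in ordinary percolation with
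parameter~$t_0$ the cube~$B(31)$ is joined to the boundary of~$B(n - 30)$.
It decays exponentially if~$t_0 < p_c$.
This proves the lemma with~$p_* := \min \{ p_c + 1 / (2 C_0), (1 + p_c) / 2
\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:diluted}}
\label{ss:proof diluted}
Let~$p_*$ be given by Lemma~\ref{l:erasing}.
We may assume~$r \ge 110$.
By Lemma~\ref{l:loop} there is~$j$ such that a loop is
$(j, \frac{1}{2})$-forgetful.

Condition on~$\omega$, and form a system of cells as follows.
Each loop that is contained in~$\Lambda$ and contains neither~$x$ nor~$y$ is a
cell, with~$q_c = \frac{1}{2}$.
Each remaining open edge in~$\Lambda$ is a cell with two terminals,
with~$q_c = 1$.
The potential of this system is~\eqref{e:diluted}, and~$x$ and~$y$ are outer.
Realize the percolation of the Main Lemma by declaring a loop cell~$S_z$ open
when~$z$ is not marked, with~$s = \frac{1}{2}$.

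Suppose~$x$ is connected to~$y$.
Replacing each loop cell that is used by the edge between its terminals, we
get an open path of~$\omega$ from~$x$ to~$y$ that uses no edge of a marked loop
cell.
Consider the part of it that goes from its last visit to~$B(5)$ to its next
exit from~$B(r - 10)$.
Every loop that meets this part is one of our cells, so this part is open in
the reduced configuration.
Thus~$H_{r - 10}$ occurs.

By Jensen's inequality and the Main Lemma,
$$ |\Cross(x, y)|^{2j}
\le
\E \left[ \, \big| \E [ \langle \sigma_x \sigma_y \rangle_\beta
\langle \sigma_x \sigma_y \rangle_{\beta'} \mid \omega ] \big|^{2j} \right]
\le
\P(H_{r - 10}). $$
The estimate of the theorem now follows from Lemma~\ref{l:erasing}.
For fixed~$r$ and a large cube~$\Lambda$, it applies to all but a vanishing
proportion of the pairs~$(x, y)$.
By~\eqref{e:overlap} this gives the assertion on the overlap.
\qed

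\section{The hierarchical lattice}
\label{s:hierarchical}
In this section we prove Theorem~\ref{t:hierarchical} and
Corollary~\ref{c:sign changes}.
The ingredient for chaos is in~\S\ref{ss:diamonds}, and the one for order is
in~\S\ref{ss:order}.
They are combined in~\S\ref{ss:proof hierarchical}.

For real numbers~$u$ and~$v$ put~$u \star v := \artanh ( \tanh u \tanh v )$.

\subsection{Diamonds}
\label{ss:diamonds}
A \emph{diamond} is the graph~$G_1$ with its Gaussian couplings, viewed as a
cell with terminals~$a$ and~$b$.

\begin{lemm}
\label{l:diamond}
A diamond is forgetful.
\end{lemm}

\begin{proof}
Put
$$ g_\beta(u, v) := \beta^{-1} \big( (\beta u) \star (\beta v) \big)
\quad \text{and} \quad
g_\infty(u, v) := \sign(u v) \min \{ |u|, |v| \}. $$
We have~$\cE = \R$ and~$(X, Y) = Z_1 + Z_2 + Z_3 + Z_4$, where the~$Z_i$ are
independent and each is the image of a standard Gaussian vector by the
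map~$(g_\beta, g_{\beta'})$.

The Jacobian of this map is nonzero almost everywhere.
Indeed, for finite~$\beta'$ it is analytic, and the expansion
$$ g_\beta(u, v)
=
\beta u v - \tfrac{1}{3} \beta^3 u v (u^2 + v^2)
+ O \big( (u^2 + v^2)^3 \big) $$
shows that its term of lowest order is a nonzero multiple of~$u v (v^2 - u^2)$.
For~$\beta' = +\infty$, on the set~$0 < |u| < |v|$ we have~$g_\infty = \pm u$
and~$\partial_v g_\beta \neq 0$, and the case~$0 < |v| < |u|$ is symmetric.
So~$Z_1$ has a density~$\phi$ on~$\R^2$.
Thus~$(X, Y)$ has a density, and its law is absolutely continuous with respect
to the product of its marginals.
This gives condition~(a) of Lemma~\ref{l:mixing} with~$k = 1$.

The density~$\phi$ is even.
The convolution of~$\min \{ \phi, 1 \}$ with itself is continuous and positive
at~$0$, so the density of~$Z_1 + Z_2$ is positive almost everywhere on a
square~$(-2\delta, 2\delta)^2$.
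Hence the density of~$(X, Y)$ is positive almost everywhere
on~$z + (-\delta, \delta)^2$, for each~$z$ in the support of~$Z_3 + Z_4$.
The second coordinates of these points~$z$ are dense in~$\R$.
If~$P f = f$, then by~\eqref{e:positive} the variable~$f(Y)$ is almost surely
equal to a function of~$X$.
By Fubini's theorem~$f$ is almost everywhere constant on the second projection
of each of these squares, and therefore on~$\R$.
This gives condition~(b).
\end{proof}

\subsection{Spin-glass order}
\label{ss:order}
We use the Babenko--Beckner inequality~\cite{Bec75} in the following form.
If~$\widehat{\phi}(\zeta) := \int_\R \phi(t) \exp(- 2 \pi i t \zeta) \dd t$,
then
\begin{equation}
\label{e:Babenko}
\int_\R | \widehat{\phi} |^4
\le
\frac{4}{3 \sqrt{3}} \left( \int_\R |\phi|^{4/3} \right)^3.
\end{equation}

\begin{lemm}
\label{l:order}
There is~$M_0 > 0$ with the following property.
Let~$K$ be a symmetric random variable such that~$|K|$ has a density bounded
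by~$M \le M_0$, and let~$\widetilde{K}$ be an independent copy of~$K$.
If~$K'$ is the sum of four independent copies of~$K \star \widetilde{K}$,
then~$|K'|$ has a density bounded by~$0.98 \, M$.
\end{lemm}

\begin{proof}
Assume~$M \le 1$ and put~$T := M^{-1/2}$.
The terms~$o(1)$ below go to zero with~$M$, uniformly in the law of~$K$.

\partn{1}
For~$0 < u \le v$ we have~$u \star v = \frac{1}{2} \log \big( \cosh(v + u) /
\cosh(v - u) \big)$.
Hence~$u - 1 \le u \star v \le u$, and
$$ \partial_u (u \star v)
=
\tfrac{1}{2} \big( \tanh(v + u) + \tanh(v - u) \big)
\ge
\max \left\{ \tanh(v - u), \tfrac{1}{2} \tanh v \right\}. $$
Let~$\mu$ be the law of~$|K|$, and put~$S(t) := \mu([t, +\infty))$
and~$L := |K \star \widetilde{K}|$.
Changing variables in the smaller of~$|K|$ and~$|\widetilde{K}|$, we see
that~$L$ has a density~$f$ with
$$ f(t) \le 2 M \int \frac{\dd \mu(v)}{\partial_u (u \star v)}. $$
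The integral is over those~$v$ for which the equation~$u \star v = t$ has a
solution~$u$ in~$(0, v]$, and the derivative is taken at this solution.
For such~$v$ we have~$v \ge t$ and~$u \le t + 1$.
If~$v \ge t + T + 1$, the derivative is at least~$\tanh T$.
The remaining values of~$v$ have measure at most~$M (T + 1)$, and for them the
derivative is at least~$\frac{1}{2} \tanh t$.
Therefore
\begin{equation}
\label{e:density}
f(t)
\le
2 M \left( \frac{S(t)}{\tanh T} + \frac{2 M (T + 1)}{\tanh t} \right).
\end{equation}

\partn{2}
Put~$N := \min \{ |K|, |\widetilde{K}| \}$.
The variable~$S(N)$ is the maximum of two independent uniform variables
on~$[0, 1]$, so~$\E [ S(N)^{1/3} ] = \frac{6}{7}$.
Since~$L \ge N - 1$, we have~$S(L) \le S(N) + M$.
Moreover,
$$ \E \left[ (\tanh L)^{-1/3} \right]
=
\left( \E \left[ (\tanh |K|)^{-1/3} \right] \right)^2 $$
is bounded by an absolute constant, because the density of~$|K|$ is at
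most~$1$.
By~\eqref{e:density} and the subadditivity of the cube root,
$$ \int_0^{+\infty} f^{4/3}
=
\E \left[ f(L)^{1/3} \right]
\le
(2 M)^{1/3} \left( \tfrac{6}{7} + o(1) \right). $$

\partn{3}
The density of~$K \star \widetilde{K}$ is~$\phi(t) := \frac{1}{2} f(|t|)$, so
$\int \phi^{4/3} \le M^{1/3} ( \frac{6}{7} + o(1) )$.
By Fourier inversion the density of~$K'$ is bounded by~$\int | \widehat{\phi}
|^4$.
By~\eqref{e:Babenko}, that of~$|K'|$ is bounded by
$$ \frac{8}{3 \sqrt{3}} \left( \frac{6}{7} + o(1) \right)^3 M. $$
Since~$\frac{8}{3 \sqrt{3}} \left( \frac{6}{7} \right)^3 = \frac{576}{343
\sqrt{3}} < 0.97$, the lemma follows.
\end{proof}

\subsection{Proofs of Theorem~\ref{t:hierarchical} and
Corollary~\ref{c:sign changes}}
\label{ss:proof hierarchical}
The graph~$G_{k + 1}$ can also be described as four parallel branches
from~$a$ to~$b$, each made of two copies of~$G_k$ in series.

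\begin{proof}[Proof of Theorem~\ref{t:hierarchical}]
The model on~$G_n$ is a system of diamonds, one for each edge of~$G_{n - 1}$.
By Lemma~\ref{l:diamond} there is~$j$ such that a diamond is
$(j, \frac{1}{8})$-forgetful.
Let~$q_k$ be the probability that~$a$ is connected to~$b$ in bond percolation
on~$G_k$ with parameter~$\frac{1}{8}$.
Then~$q_0 = \frac{1}{8}$ and~$q_{k + 1} \le 4 q_k^2$, so~$4 q_k \le 2^{-2^k}$.
The Main Lemma gives
$$ \left| \E [ m_n(\beta) m_n(\beta') ] \right|^{2j}
\le
q_{n - 1}
\le
2^{- 2^{n - 1}}, $$
which is the first assertion.

For finite~$\beta$ write~$m_n(\beta) = \tanh K_n$.
The variable~$K_0$ is a centered Gaussian of variance~$\beta^2$, so the density
of~$|K_0|$ is at most~$1 / \beta$.
By the description of~$G_{n + 1}$ above, the law of~$K_{n + 1}$ is obtained
from that of~$K_n$ as in Lemma~\ref{l:order}.
So for~$\beta \ge \beta_0 := 1 / M_0$ the density of~$|K_n|$ is at
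most~$0.98^n M_0$.
Thus~$|K_n| \to +\infty$ and~$|m_n(\beta)| \to 1$ in probability.
For~$\beta = +\infty$ we have~$|m_n(\beta)| = 1$ almost surely.

Finally, let~$\beta_0 \le \beta < \beta'$.
Every limit law of~$(m_n(\beta), m_n(\beta'))$ is carried by~$\spins^2$.
Its coordinates have mean zero by symmetry, and their product has mean zero by
the first assertion.
So it is the uniform law.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sign changes}]
Let~$I$ be a nonempty open interval in~$[\beta_0, +\infty)$, and choose~$k$
distinct points in it.
By Theorem~\ref{t:hierarchical}, the second moment of the average of the signs
of~$m_n$ at these points converges to~$1 / k$.
So the upper limit of the probability that~$m_n$ does not change sign in~$I$
is at most~$1 / k$.
As~$k$ is arbitrary, this probability goes to zero.
The corollary follows by applying this to any finite number of disjoint
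subintervals.
\end{proof}

\begin{thebibliography}{BBDT22}

\bibitem[AG91]{AizGri91}
M.~Aizenman and G.~Grimmett.
Strict monotonicity for critical points in percolation and ferromagnetic
models.
\emph{J. Stat. Phys.} 63 (1991), 817--835.

\bibitem[AL26]{AroLop26}
P.~M. Aronow and P.~Lopatto.
Overlap structure of mixed even $p$-spin models.
arXiv:2609.17442.

\bibitem[BB87]{BanBra87}
J.~R. Banavar and A.~J. Bray.
Chaos in spin glasses: A renormalization-group study.
\emph{Phys. Rev. B} 35 (1987), 8888--8890.

\bibitem[BBDT22]{BarBisDalThi22}
S.~Barbieri, R.~Bissacot, G.~Dalle~Vedove, and P.~Thieullen.
Zero-temperature chaos in bidimensional models with finite-range potentials.
arXiv:2208.10346.

\bibitem[Bec75]{Bec75}
W.~Beckner.
Inequalities in Fourier analysis.
\emph{Ann. of Math.} 102 (1975), 159--182.

\bibitem[BM87]{BraMoo87}
A.~J. Bray and M.~A. Moore.
Chaotic nature of the spin-glass phase.
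\emph{Phys. Rev. Lett.} 58 (1987), 57--60.

\bibitem[Cha23]{Cha23}
S.~Chatterjee.
Spin glass phase at zero temperature in the Edwards--Anderson model.
arXiv:2301.04112.

\bibitem[CH10]{ChaHoc10}
J.-R. Chazottes and M.~Hochman.
On the zero-temperature limit of Gibbs states.
\emph{Comm. Math. Phys.} 297 (2010), 265--281.

\bibitem[CS20]{ChaShi20}
J.-R. Chazottes and M.~Shinoda.
On the absence of zero-temperature limit of equilibrium states for
finite-range interactions on the lattice~$\Z^2$.
arXiv:2010.08998.

\bibitem[CKS24]{CheKimSen24}
W.-K. Chen, H.~Kim, and A.~Sen.
Disorder chaos in short-range, diluted, and L\'evy spin glasses.
Preprint, 2024.

\bibitem[CRL15]{CorRiv15}
D.~Coronel and J.~Rivera-Letelier.
Sensitive dependence of Gibbs measures at low temperatures.
\emph{J. Stat. Phys.} 160 (2015), 1658--1683.

\bibitem[EA75]{EdwAnd75}
S.~F. Edwards and P.~W. Anderson.
Theory of spin glasses.
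\emph{J. Phys. F} 5 (1975), 965--974.

\bibitem[vER07]{vEnRus07}
A.~C.~D. van Enter and W.~M. Ruszel.
Chaotic temperature dependence at zero temperature.
\emph{J. Stat. Phys.} 127 (2007), 567--573.

\bibitem[FH86]{FisHus86}
D.~S. Fisher and D.~A. Huse.
Ordered phase of short-range Ising spin-glasses.
\emph{Phys. Rev. Lett.} 56 (1986), 1601--1604.

\bibitem[GGH26]{GanGinHim26}
S.~Ganguly, V.~Ginsburg, and Z.~Himwich.
Temperature chaos in directed polymers.
arXiv:2607.18194.

\bibitem[GST23]{GaySabTaa23}
L.~Gayral, M.~Sablik, and S.~Taati.
Characterisation of the set of ground states of uniformly chaotic
finite-range lattice models.
arXiv:2302.07326.

\bibitem[Gri99]{Gri99}
G.~Grimmett.
\emph{Percolation}, second edition.
Springer, 1999.

\bibitem[MBK82]{McKBerKir82}
S.~R. McKay, A.~N. Berker, and S.~Kirkpatrick.
Spin-glass behavior in frustrated Ising models with chaotic
renormalization-group trajectories.
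\emph{Phys. Rev. Lett.} 48 (1982), 767--770.

\bibitem[NS03]{NewSte03}
C.~M. Newman and D.~L. Stein.
Ordering and broken symmetry in short-ranged spin glasses.
\emph{J. Phys.: Condens. Matter} 15 (2003), R1319--R1364.

\bibitem[NH92]{NifHil92}
M.~Nifle and H.~J. Hilhorst.
New critical-point exponent and new scaling laws for short-range Ising spin
glasses.
\emph{Phys. Rev. Lett.} 68 (1992), 2992--2995.

\bibitem[Pan16]{Pan16}
D.~Panchenko.
Chaos in temperature in generic $2p$-spin models.
\emph{Comm. Math. Phys.} 346 (2016), 703--739.

\end{thebibliography}

\end{document}
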